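\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\swapnumbers

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem*{carleson}{Carleson's Theorem}
\newtheorem*{radmen}{Rademacher--Menshov Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}

\begin{document}

\title{Carleson's Theorem for Orthogonal Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be any measure on the line with finite moments, let $w$ be the density of its absolutely continuous part, and let $p_n$ be its orthonormal polynomials. We show that for each square summable sequence $c$,
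\begin{equation*}
\sum_{n=0}^\infty c_np_n(x)\qquad\text{converges for almost every $x$ with $w(x)>0$.}
\end{equation*}
Thus Carleson's theorem holds for the polynomials of every weight. We also construct a singular continuous measure for which such a series diverges almost everywhere. Convergence is derived from a weak type inequality that controls all degrees and all scales at once.
\end{abstract}

\maketitle

\section{The Main Theorem}

Our subject is the pointwise convergence of expansions in orthogonal polynomials, with no assumption on the size or smoothness of the weight. Let $\mu=w\,dx+\mu_{\rm s}$ be a probability measure on $\R$ with infinite support and finite moments, where $\mu_{\rm s}$ is singular. Let $p_0,p_1,\dots$ be its orthonormal polynomials, with $\deg p_n=n$ and positive leading coefficients. The maximal partial sum of a sequence $c$ is
\begin{equation}\label{e.S}
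\mathcal Sc(x)\eqdef\sup_n\Bigl|\sum_{k<n}c_kp_k(x)\Bigr|.
\end{equation}

\begin{theorem}\label{t.main}
There is an absolute constant $C$ with the following property. For every $\mu$, the set $\{w>0\}$ is, up to a Lebesgue null set, a countable union of measurable sets $E$, each of which satisfies
\begin{equation}\label{e.weak}
\bigl|\{x\in E:\sqrt{w(x)}\,\mathcal Sc(x)>\lambda\}\bigr|\le C\lambda^{-2}\|c\|_2^2
\end{equation}
for all $c\in\ell^2$ and $\lambda>0$.
\end{theorem}

The inequality is proved for the sake of the next statement.

\begin{corollary}\label{c.main}
For every $\mu$ and every $c\in\ell^2$, the series $\sum c_np_n(x)$ converges for Lebesgue almost every $x$ with $w(x)>0$. If $\mu$ has no singular continuous part, it converges $\mu$ almost everywhere.

In particular, let $w$ be any nonnegative integrable weight on a bounded interval. Then the expansion of each $f\in L^2(w)$ in the polynomials of $w$ converges to $f$ almost everywhere on $\{w>0\}$.
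\end{corollary}

The singular continuous part has to be excluded.

\begin{theorem}\label{t.div}
There are a compactly supported singular continuous measure $\mu$ and a sequence $c\in\ell^2$ such that $\mathcal Sc=\infty$ $\mu$ almost everywhere.
\end{theorem}

These results should be compared with two classical ones.

\begin{carleson}
If $c\in\ell^2(\Z)$, then $\sum_{|k|\le n}c_ke^{ik\theta}$ converges for almost every $\theta$.
\end{carleson}

\begin{radmen}
If $\sum|c_n|^2\log^2(n+2)<\infty$, then $\sum c_n\phi_n$ converges almost everywhere, for every orthonormal system $\{\phi_n\}$.
\end{radmen}

Carleson's theorem \cite{Car} is Corollary~\ref{c.main} for the two Chebyshev weights. We do not use it. The Rademacher--Menshov theorem is sharp for general orthonormal systems, and as far as we know it has remained the best result for the polynomials of an arbitrary weight, even a weight bounded above and below on $[-1,1]$. For background on the problem see \cite{Ale,Fre,Nev}. A recent use of the logarithmic condition in spectral theory is in \cite{DM}.

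Carleson's theorem was extended to the classical families by Gilbert \cite{Gil} and Pollard \cite{Pol}, and to generalized Jacobi weights by Badkov \cite{Bad}, among others. These proofs use bounds or asymptotics for $p_n$ to return to the trigonometric case. That route is closed for rough weights. Rakhmanov \cite{Rak} showed that a weight bounded below can have unbounded polynomials. Avila \cite{Avi} showed that solutions of the three term recurrence can be unbounded on a part of the absolutely continuous spectrum of positive measure. Under Szeg\H{o}'s condition, the pointwise behavior of the polynomials themselves is the subject of the nonlinear Carleson problem \cite{MTT,BD,Polt}, and Denisov \cite{Den} has recently shown that its strong form fails. Our argument needs no pointwise information about $p_n$. The closest negative result that we know is Mnatsakanyan's \cite{Mna}, for orthogonal rational functions with varying poles.

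The plan of the proof resembles that of the Wiener--Wintner theorem of Lacey and Terwilleger \cite{LTe}; see \cite{BJT} for a recent extension of that theorem. They let the scale vary together with the modulation. The oscillation in the scale then has to be understood only on a single tree, where the modulation is frozen, and the trees are counted by energy as in Lacey and Thiele \cite{LTh}. For us the degree $n$ is the modulation, and the scale is the imaginary part of a spectral parameter $z$. Wave packets are replaced by two dimensional subspaces for the inner product $\im(J-z)^{-1}$, where $J$ is the Jacobi matrix.

We move $z$ along a Brownian path, in the manner of Burkholder, Gundy and Silverstein \cite{BGS}. The induction over levels, with exceptional sets of very small measure, is modelled on Carleson's original argument. Lemma~\ref{l.reflect} is a variant of the value distribution argument of Breimesser and Pearson \cite{BP} and Remling \cite{Rem}. The construction for Theorem~\ref{t.div} is a degenerate case of the polynomial mappings of Geronimo and Van Assche \cite{GVA}.

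We write $X\lesssim Y$ when $X\le CY$ with an absolute constant $C$.

\section{Deduction of Theorem~\ref{t.main}}

We derive the theorem from an inequality for Jacobi matrices on $\Z$. Let
\begin{equation*}
(Ju)_k=a_ku_{k+1}+b_ku_k+a_{k-1}u_{k-1},\qquad a_k>0,\ b_k\in\R,
\end{equation*}
be essentially self-adjoint on the finitely supported sequences. We recall some standard facts \cite[Chapters 1, 2]{Tes}. For $z=x+iy$ in the upper half plane $\C_+$, the equation $Ju=zu$ has a solution $\psi$ that is square summable at $+\infty$ and a solution $\chi$ that is square summable at $-\infty$. They have no zeros, and can be chosen analytic in $z$. The Wronskian
\begin{equation*}
[u,v]_n=a_{n-1}(u_{n-1}v_n-u_nv_{n-1})
\end{equation*}
of two solutions with the same $z$ does not depend on $n$. With $M_n=-\psi_n/(a_{n-1}\psi_{n-1})$ we have
\begin{gather}
\label{e.flux}
\Phi_n\eqdef y\sum_{k\ge n}|\psi_k|^2=\frac{[\psi,\bar\psi]_n}{2i}=a_{n-1}^2|\psi_{n-1}|^2\im M_n,\\
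\label{e.green}
\langle(J-z)^{-1}\delta_k,\delta_n\rangle=\frac{\chi_k\psi_n}{[\chi,\psi]},\qquad k\le n.
\end{gather}

From here on, $u$ and $v$ are real, finitely supported sequences. We write $\psi(v)=\sum v_k\psi_k$, and likewise for $\chi$. Define
\begin{equation*}
(u,v)_z\eqdef\im\langle(J-z)^{-1}u,v\rangle,\qquad \|v\|_z^2\eqdef(v,v)_z .
\end{equation*}
This is an inner product, it is harmonic in $z$, and $\|v\|_z^2\le\|v\|_2^2/y$.

Let $V_n^-$ and $V_n^+$ consist of the sequences supported in $(-\infty,n]$ and in $[n-1,\infty)$. Their intersection $V_n$ is spanned by $\delta_{n-1}$ and $\delta_n$. When $k=n+1$, the two sides of \eqref{e.green} differ by a real constant. Hence
\begin{equation}\label{e.factor}
(u,v)_z=\im\frac{\chi(u)\psi(v)}{[\chi,\psi]},\qquad u\in V_n^-,\ v\in V_n^+.
\end{equation}

By \eqref{e.flux}, $\psi$ is a real linear isomorphism of $V_n$ onto $\C$. It gives $V_n$ a second norm,
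\begin{equation*}
|v|_z^2\eqdef\frac{|\psi(v)|^2}{2\Phi_n}.
\end{equation*}
The index $n$ will be clear from the context. The \emph{reflection coefficient} is
\begin{equation*}
R_n(z)\eqdef-\frac{[\chi,\bar\psi]_n}{[\chi,\psi]}.
\end{equation*}
On $V_n$, the functional $\chi$ is a multiple of $\bar\psi+R_n\psi$. Therefore
\begin{equation}\label{e.herglotz}
\frac{\chi(v)\psi(v)}{[\chi,\psi]}=i|v|_z^2\Bigl(1+R_n\frac{\psi(v)}{\overline{\psi(v)}}\Bigr),\qquad 0\ne v\in V_n.
\end{equation}
The imaginary part of this expression is $\|v\|_z^2$. So $|R_n|<1$, the functional $\chi$ is also an isomorphism of $V_n$ onto $\C$, and
\begin{equation}\label{e.norms}
(1-|R_n|)|v|_z^2\le\|v\|_z^2\le(1+|R_n|)|v|_z^2,\qquad v\in V_n.
\end{equation}

The next three sections prove the following inequality.

\begin{proposition}\label{p.max}
There is an absolute constant $0<\varepsilon\le\frac1{10}$ for which this holds. Let $\Omega\subset\C_+$ be an open set on which $|R_n|\le\varepsilon$ for all $n\ge0$. Let $Z_t$ be Brownian motion started at $z_0=x_0+iy_0\in\Omega$, and let $T$ be its exit time from $\Omega$. For every real, finitely supported $(c_k)_{k\ge0}$ and every $\lambda>0$,
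\begin{equation}\label{e.max}
\Prob\Bigl(\sup_{t<T}\ \sup_{n\ge0}\ \Phi_n(Z_t)^{-1/2}\Bigl|\sum_{k\ge n}c_k\psi_k(Z_t)\Bigr|>\lambda\Bigr)\lesssim\frac{\|c\|_2^2}{y_0\lambda^2}.
\end{equation}
\end{proposition}

When the coefficients of $J$ are constant, $\psi_k$ is an exponential in $k$. The quantity in \eqref{e.max} is then a Cauchy integral, at scale $y$, of a function modulated by the frequency $n$.

We return to $\mu$. If its moment problem is indeterminate, then $K(x)=\sum p_n(x)^2$ is finite for every $x$, see \cite{Akh}. Since $\mathcal Sc\le K^{1/2}\|c\|_2$, the inequality \eqref{e.weak} holds on every set with $|E|\sup_E wK\le1$, and the theorem follows.

So we assume that the moment problem is determinate. The recurrence coefficients $a_k,b_k$, $k\ge0$, of the $p_k$ then define an essentially self-adjoint matrix. Extend it to $\Z$ by
\begin{equation*}
a_{-1}=a,\qquad a_k=1\quad(k\le-2),\qquad b_k=b\quad(k\le-1),
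\end{equation*}
with $a>0$ and $b\in\R$ to be chosen. Normalize $\psi_{-1}=-1/a$. Then $M_0$ is the Stieltjes transform $M(z)=\int(t-z)^{-1}d\mu(t)$, we have $\Phi_0=\im M$, and
\begin{equation}\label{e.second}
\psi_k(z)=\tilde p_k(z)+M(z)p_k(z),\qquad k\ge0,
\end{equation}
where the $\tilde p_k$ are real polynomials. Let $\Sigma$ be the set of $x$ for which $M(x)=\lim_{y\downarrow0}M(x+iy)$ exists and lies in $\C_+$. Up to null sets, $\Sigma=\{w>0\}$ and $\im M=\pi w$.

\begin{lemma}\label{l.reflect}
For almost every $x_0\in\Sigma$ one can choose $a$ and $b$, and a harmonic function $\Theta\ge0$ on $\C_+$, so that
\begin{equation*}
\sup_n|R_n(z)|\le\Theta(z),\qquad \lim_{y\downarrow0}\Theta(x_0+iy)=0.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\omega(z)$ be the root of $\omega+\omega^{-1}=z-b$ in the unit disc. It extends continuously to $\R$, and we can take $\chi_{-1}=1$ and $\chi_0=1/(a\omega)$. For $x\in\Sigma$, both $\chi$ and $\psi$ have vertical limits at $x$, and $\psi,\bar\psi$ are independent solutions of $Ju=xu$. The bound $|R_0|<1$ prevents $[\chi,\psi]$ from vanishing at $x$. Thus $R_n(x+iy)$ has a limit $R(x)$. This limit is a ratio of Wronskians of solutions, so it does not depend on $n$.

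Put $\theta=\arcsin|R|$ on $\Sigma$ and $\theta=\pi/2$ elsewhere, and let $\Theta$ be the Poisson integral of $\theta$. Fix $0\ne v\in V_n$. The function \eqref{e.herglotz} maps $\C_+$ analytically into itself. Its argument, less $\pi/2$, is a bounded harmonic function whose boundary values are at most $\theta$ in modulus. So it is at most $\Theta$ in modulus. Maximizing over $v$ at a given point gives $\arcsin|R_n|\le\Theta$.

Now let $x_0$ be a density point of $\Sigma$ at which $M$ is approximately continuous. Take $a=|M(x_0)|^{-1/2}$. As $b$ varies, $1/\omega(x_0)$ covers the upper unit semicircle, so we can arrange that $1/\omega(x_0)=-\overline{M(x_0)}/|M(x_0)|$. Then $\chi_0/\chi_{-1}=\overline{\psi_0/\psi_{-1}}$ at $x_0$, which says that $R(x_0)=0$. Since $R(x)$ is a continuous function of $x$ and $M(x)$, the bounded function $\theta$ has approximate limit zero at $x_0$. Hence $\Theta(x_0+iy)\to0$.
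\end{proof}

To prove Theorem~\ref{t.main} it is enough, by exhaustion, to show that every $\Sigma'\subset\Sigma$ of positive measure contains a set $E$ of positive measure that satisfies \eqref{e.weak}. Choose a density point $x_0$ of $\Sigma'$ to which the lemma applies. Let $\Omega=\{\Theta<\varepsilon\}$ and $z_0=x_0+iy_0$, with $y_0$ small. Let $T_0$ be the time at which $Z$ reaches $\R$, and put
\begin{equation*}
\kappa(x)=\Prob(T=T_0\mid Z_{T_0}=x).
\end{equation*}
Optional stopping gives $\Prob(T<T_0)\le\Theta(z_0)/\varepsilon$. On $I=(x_0-y_0,x_0+y_0)$ the density of $Z_{T_0}$ is at least $1/(2\pi y_0)$. Therefore
\begin{equation*}
|I\cap\{\kappa<\tfrac12\}|\le4\pi y_0\Theta(z_0)/\varepsilon=o(y_0),
\end{equation*}
and $E=\Sigma'\cap I\cap\{\kappa\ge\frac12\}$ has positive measure when $y_0$ is small.

We may assume that $c$ is real and finitely supported. Let $S$ be the set on the left of \eqref{e.weak}. At almost every $x\in S$, some tail satisfies $\sqrt w\,|\sum_{k\ge n}c_kp_k|>\lambda/2$. Taking imaginary parts in \eqref{e.second} gives
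\begin{equation*}
\Phi_0(x)^{-1/2}\Bigl|\sum_{k\ge n}c_k\psi_k(x)\Bigr|\ge\sqrt{\pi w(x)}\,\Bigl|\sum_{k\ge n}c_kp_k(x)\Bigr|>\frac\lambda2 .
\end{equation*}
A bounded analytic function converges along almost every Brownian path to its boundary value \cite{Dur}. Applied to $(M-i)/(M+i)$, this shows that $M(Z_t)\to M(Z_{T_0})$. Also $\Phi_n\le\Phi_0$. So on the event $\{T=T_0,\ Z_{T_0}\in S\}$, the supremum in \eqref{e.max} almost surely exceeds $\lambda/2$. This event has probability at least $|S|/(4\pi y_0)$, and \eqref{e.weak} follows.

For Corollary~\ref{c.main}, apply \eqref{e.weak} to $c\mathbf 1_{[N,\infty)}$ and let $N\to\infty$. At an atom $x$ of $\mu$ we have $\sum p_n(x)^2\le1/\mu(\{x\})$, so the series converges absolutely there. When the support is bounded, the polynomials are dense in $L^2(\mu)$, and this identifies the limit.

\section{Decomposition and Main Proposition}

We now work under the hypotheses of Proposition~\ref{p.max}. Let $c$ be supported in $[0,N)$, and put
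\begin{equation*}
\mathcal E\eqdef\|c\|_2^2/y_0 .
\end{equation*}
All times are less than $T$. A subscript $t$ means evaluation at $Z_t$, and is omitted when only one time is involved. The Brownian filtration is $\mathcal F_t$.

We call the indices $k\in[0,N)$ \emph{sites}. We attach $V_n$ to a \emph{vertex} $n$, which lies between the sites $n-1$ and $n$. Thus an interval of sites $[l,r)$ has the vertices $l,\dots,r$. The restriction of $c$ to it is $c_{[l,r)}$.

Let $\Pi_n=\Pi_n^z$ be the orthogonal projection onto $V_n$ for $(\cdot,\cdot)_z$. The factorization \eqref{e.factor} identifies it:
\begin{equation}\label{e.markov}
\begin{aligned}
\psi(\Pi_nv)&=\psi(v)&&\text{and}\quad v-\Pi_nv\perp V_n^-&&\text{for }v\in V_n^+,\\
\chi(\Pi_nu)&=\chi(u)&&\text{and}\quad u-\Pi_nu\perp V_n^+&&\text{for }u\in V_n^-.
\end{aligned}
\end{equation}

The \emph{length} of a site, and of an interval of sites, is
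\begin{equation*}
\ell_k(z)\eqdef\min\Bigl\{1,\log\frac{\Phi_k}{\Phi_{k+1}}\Bigr\},\qquad L[l,r)\eqdef\sum_{l\le k<r}\ell_k .
\end{equation*}
Intervals of length about one play the role of the frequency intervals of tiles. For $v\in V_r$ and $l<r$, we have $|\Pi_lv|^2=|v|^2\Phi_r/\Phi_l$. By \eqref{e.norms} this gives $\|\Pi_lv\|^2\le3e^{-L[l,r)}\|v\|^2$. Consequently
\begin{equation}\label{e.angle}
|(u,v)|\le\tfrac1{12}\|u\|\|v\|,\qquad u\in V_l,\ v\in V_r,\ L[l,r)\ge7.
\end{equation}

Fix a \emph{level} $\sigma>0$. We define vectors $A_n(t),B_n(t)\in V_n$ for $0\le n\le N$, and a stopping time $\tau_k$ at which the site $k$ is \emph{removed}. The site is \emph{alive} for $t<\tau_k$. A \emph{block} is a maximal interval of live sites. Sites are removed in intervals, which we call \emph{windows}.

\smallskip
\emph{The start.} Scan the sites from left to right, adding up $c_k^2$. Each time the sum exceeds $y_0\sigma^2/16$, remove the current site at time zero, as a window by itself, and reset the sum to zero. For such a site $k$, put $B_k=0$ and $A_{k+1}=0$ for all time. Also put $A_0=0$, $B_N=0$ and $\tau_N=0$.

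\smallskip
\emph{The evolution.} While the site $k$ is alive,
\begin{equation}\label{e.rec}
B_k=\Pi_k(c_k\delta_k+B_{k+1}),\qquad A_{k+1}=\Pi_{k+1}(A_k+c_k\delta_k),
\end{equation}
the projections being taken at $Z_t$. When the site is removed, $B_k$ and $A_{k+1}$ keep their current values forever. All of these processes are continuous. A block $I=[l,r)$ carries the sequence
\begin{equation*}
f_I\eqdef A_l+c_{[l,r)}+B_r,
\end{equation*}
which is constant as long as the block is unchanged. By \eqref{e.markov}, for $l\le n\le r$,
\begin{equation}\label{e.block}
A_n=\Pi_n(A_l+c_{[l,n)}),\quad B_n=\Pi_n(c_{[n,r)}+B_r),\quad A_n+B_n=\Pi_nf_I.
\end{equation}
At time zero, each of these three vectors has norm at most $\sigma/4$.

\smallskip
\emph{The removals.} Wait until $\|A_n+B_n\|=\sigma$ at some vertex $n$ of a block $[l,r)$. If there are several, take the leftmost. Let $l'$ be the largest vertex of the block with $l'<n$ and $L[l',n)\ge7$, or let $l'=l$ if there is none. Define $r'$ symmetrically, to the right of $n$. Remove the window $[l',r')$ and continue, at the same instant if necessary. Each window contains a site, so there are at most $N$ removals.

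\smallskip
Every window has length at most $16$ when it is removed. At all times,
\begin{equation}\label{e.size}
\|A_n+B_n\|\le\sigma\qquad\text{at every vertex of a block.}
\end{equation}

The sum $A_n+B_n$ corresponds to a wave packet coefficient, and $B_n$ alone to a truncated singular integral. The main proposition passes from the first to the second.

\begin{proposition}\label{p.main}
There is an absolute constant $0<\sigma_0<1$ with the following property. Put $\sigma_j=\sigma_0^{2^j}$, and let $B_n^j$ be the process of level $\sigma_j$. Outside an event of probability $\lesssim\mathcal E$, no site is ever removed at level $\sigma_0$, and for all $j\ge0$ and $t<T$,
\begin{equation}\label{e.claim}
\|B_n^j(t)\|_t\le\sigma_j^{1/2}\qquad\text{at every vertex of a block of level $\sigma_j$.}
\end{equation}
\end{proposition}

\subsection*{The Deduction of Proposition~\ref{p.max}}
If no site is removed at level $\sigma_0$, then $B_n^0=\Pi_nc_{[n,N)}$ at all times. By \eqref{e.markov} and \eqref{e.norms},
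\begin{equation*}
\Phi_n^{-1/2}\Bigl|\sum_{k\ge n}c_k\psi_k\Bigr|=\sqrt2\,|B_n^0|\le2\|B_n^0\| .
\end{equation*}
So \eqref{e.claim} gives \eqref{e.max} for $\lambda=2\sigma_0^{1/2}$. Multiplying $c$ by a constant gives it for every $\lambda$.

\section{Main Lemmas}

Three lemmas are needed. The ``Size Lemma'' counts the windows.

\begin{lemma}\label{l.size}
The expected number of windows of level $\sigma$ is at most $18\sigma^{-2}\mathcal E$.
\end{lemma}

\begin{proof}
The initial scan produces at most $16\sigma^{-2}\mathcal E$ windows. For the others, consider the energy $\sum_I\|f_I\|_t^2$, summed over the blocks. It is nonnegative and starts from at most $\mathcal E$. Between removals it is a harmonic function of $Z_t$. We show that each removal lowers it by at least $\sigma^2/2$. Optional stopping then bounds the expected number of removals by $2\sigma^{-2}\mathcal E$.

Let $[l',r')$ be removed from $I=[l,r)$ because of the vertex $n$. Put
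\begin{equation*}
f_-=A_l+c_{[l,l')}-A_{l'},\quad f_0=A_{l'}+c_{[l',r')}+B_{r'},\quad f_+=c_{[r',r)}+B_r-B_{r'} .
\end{equation*}
Then $f_I=f_-+f_0+f_+$. By \eqref{e.markov}, $f_-\perp V_{l'}^+$ and $f_+\perp V_{r'}^-$, so the three terms are orthogonal. For $l'\le k\le r'$, write $v_k=A_k+B_k=\Pi_kf_0$.

If $l'>l$, a block survives on the left, and it carries $f_-+v_{l'}$. If $r'<r$, a block survives on the right, and it carries $f_++v_{r'}$. Otherwise $f_-=0$, or $f_+=0$, respectively. Let $\mathcal V$ consist of $n$, of $l'$ if $l'>l$, and of $r'$ if $r'<r$. Put $S=\sum_{k\in\mathcal V}\|v_k\|^2$, which is at most $3\sigma^2$. Since $\|v_n\|=\sigma$, the energy drops by exactly
\begin{equation*}
\|f_0\|^2-S+\sigma^2 .
\end{equation*}
Any two vertices of $\mathcal V$ are separated by length at least $7$. So \eqref{e.angle} gives
\begin{equation*}
S=\Bigl(f_0,\sum_{k\in\mathcal V}v_k\Bigr)\le\|f_0\|\bigl(\tfrac76S\bigr)^{1/2}.
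\end{equation*}
Thus $\|f_0\|^2\ge\frac67S\ge S-\sigma^2/2$, as required.
\end{proof}

The ``Comparison Lemma'' says that two levels nearly agree on a long interval that is alive for both.

\begin{lemma}\label{l.compare}
Let $B_n$ and $B_n'$ be the processes of levels $\sigma$ and $\sigma'\le\sigma$. Suppose that, at some time, all sites of $[l,r)$ are alive at both levels, and that either $r=N$ or $L[l,r)\ge7$. Then at that time
\begin{equation*}
\|B_n-B_n'\|\le3\sigma,\qquad l\le n\le r.
\end{equation*}
\end{lemma}

\begin{proof}
Put $u_n=A_n-A_n'$ and $v_n=B_n-B_n'$. The coefficients $c_k$ cancel in \eqref{e.rec}, so $u_n=\Pi_nu_l$ and $v_n=\Pi_nv_r$. It is therefore enough to bound $v_r$. If $r=N$, it is zero. Otherwise \eqref{e.size} gives $\|u_n+v_n\|\le2\sigma$, and \eqref{e.angle} yields
\begin{equation*}
\|v_r\|\le2\sigma+\tfrac1{12}\|u_l\|,\qquad \|u_l\|\le2\sigma+\tfrac1{12}\|v_r\| .
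\end{equation*}
Hence $\|v_r\|\le3\sigma$.
\end{proof}

An interval of bounded length at time $s$, followed through all later times, is our version of a tree. The ``Tree Lemma'' controls it.

\begin{lemma}\label{l.tree}
Let $\sigma$ be smaller than an absolute constant. Let $s$ be a stopping time and $G$ an $\mathcal F_s$ measurable interval of sites. Suppose that $s<T$, that $G$ has length at most $16$ at time $s$, and that $\|B_n(s)\|_s\le4\sigma$ at every vertex of $G$. Then
\begin{equation*}
\Prob\bigl(\|B_n(t)\|_t>\sigma^{1/2}\text{ for some vertex $n$ of $G$ and some $t\in[s,T)$}\bigm|\mathcal F_s\bigr)\le\sigma^5 .
\end{equation*}
\end{lemma}

We now prove Proposition~\ref{p.main}. Take $\sigma_0\le\frac1{16}$ small enough for the Tree Lemma. For each $j$, define a decreasing set of \emph{open} sites. To begin with, all sites are open. When a window of level $\sigma_j$ or $\sigma_{j+1}$ is removed, close the open sites in it. When a maximal interval $[l,r)$ of open sites has $r\ne N$ and length at most $7$, close it. Simultaneous events are handled one at a time, windows first.

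The maximal intervals closed in a single step are the \emph{trees} of stage $j$. They are disjoint, and each has length at most $16$ when it is closed. The right end of a tree is an end of some window of level $\sigma_j$ or $\sigma_{j+1}$. So there are at most twice as many trees as windows. Since $\sigma_{j+1}=\sigma_j^2$, the Size Lemma bounds the expected number of trees of stage $j$ by $72\sigma_j^{-4}\mathcal E$.

Call a tree of stage $j$ \emph{bad} if, at level $\sigma_j$, it meets the hypotheses of the Tree Lemma at its closing time and the event in that lemma occurs. Then
\begin{equation*}
\Prob(\text{some tree is bad})\le\sum_{j\ge0}72\sigma_j\mathcal E\lesssim\mathcal E .
\end{equation*}
By the Size Lemma again, a site is removed at level $\sigma_0$ with probability $\lesssim\mathcal E$.

Assume that no tree is bad. We prove \eqref{e.claim} by downward induction on $j$. For large $j$, every site with $c_k\ne0$ is removed in the initial scan, so $B^j=0$. Suppose that \eqref{e.claim} holds for $j+1$. An open site of stage $j$ lies in an interval to which the Comparison Lemma applies. Its vertices therefore satisfy
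\begin{equation}\label{e.open}
\|B_n^j(t)\|_t\le\sigma_{j+1}^{1/2}+3\sigma_j=4\sigma_j\le\sigma_j^{1/2}.
\end{equation}
A closed site belongs to a tree, closed at some time $s$. If $s>0$, then the bound $4\sigma_j$ in \eqref{e.open} holds at the vertices of this tree for $t<s$, and by continuity at $t=s$. If $s=0$, it holds by the initial scan. The tree is not bad, so its vertices satisfy \eqref{e.claim} for all $t\ge s$. This completes the induction.

\section{Proof of Lemma~\ref{l.tree}}

We first bound the oscillation in time at one vertex. We then show that a small number of vertices control all of $G$.

Let $d$ be the distance on $\C_+$ given by $|dz|/\im z$. By \eqref{e.flux}, for $v=\alpha\delta_{n-1}+\beta\delta_n$,
\begin{equation*}
|v|_z^2=\frac{|\alpha/a_{n-1}-\beta M_n(z)|^2}{2\im M_n(z)} .
\end{equation*}
A real change of basis acts on $M_n$ by a M\"obius map, and so reduces any two values of $M_n$ to points of the imaginary axis. This shows that
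\begin{equation}\label{e.distort}
|v|_z\le e^{d(M_n(z),M_n(z'))/2}\,|v|_{z'},\qquad v\in V_n.
\end{equation}

\begin{lemma}\label{l.osc}
Let $\varepsilon$ be a sufficiently small absolute constant. Let $s<T$ be a stopping time and $n$ an $\mathcal F_s$ measurable vertex. Put $d_n(t)=d(M_n(Z_t),M_n(Z_s))$. For $K\ge1$,
\begin{equation}\label{e.osc1}
\Prob\Bigl(\sup_{s\le t<T}e^{d_n(t)/2}>2K\Bigm|\mathcal F_s\Bigr)\le K^{-130}.
\end{equation}
If moreover $|B_n(s)|_s\le\sigma/\varepsilon$, then
\begin{equation}\label{e.osc2}
\Prob\Bigl(\sup_{s\le t<\tau_n\wedge T}|B_n(t)|_t>2K\sigma/\varepsilon\Bigm|\mathcal F_s\Bigr)\le K^{-130}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, implied constants do not depend on $\varepsilon$, and probabilities are conditional on $\mathcal F_s$.

We use the following principle. Let $X$ and $Y$ be continuous and bounded on a stochastic interval $[s,\tau)$. Suppose that, between finitely many stopping times, each is an analytic function of $Z_t$, the function being known at the start of the piece. Then $X$, $Y$ and $XY$ are martingales. So the increments of $X$ and $\bar Y$ are orthogonal, and
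\begin{equation}\label{e.conformal}
\E|X_\tau-X_s|^2\le\E|(X+\bar Y)_\tau-(X+\bar Y)_s|^2\le4\sup|X+\bar Y|^2 .
\end{equation}

Choose a basis $e_1,e_2$ of $V_n$ with $|e_1|_s=1$ and with $\psi(e_2)=i\psi(e_1)$ at $Z_s$. Consider the analytic functions
\begin{equation*}
g=\frac{\psi(e_2)}{\psi(e_1)},\qquad h=\frac{\chi(e_2)}{\chi(e_1)} .
\end{equation*}
The function $g$ is the image of $M_n$ under an isometry of $\C_+$, and $g(Z_s)=i$. Moreover
\begin{equation*}
|\beta_1e_1+\beta_2e_2|_z^2=\frac{|\beta_1+\beta_2g|^2}{\im g},\qquad \frac{|h-\bar g|}{|h-g|}=|R_n|\le\varepsilon .
\end{equation*}
Let $\tau$ be the first time that $|g-i|=\frac1{10}$, or $T$ if there is none. Before $\tau$ we have $d_n<1$ and $|h-\bar g|\le3\varepsilon$. Apply \eqref{e.conformal} to $X=g$ and $Y=-h$. It gives $\Prob(\tau<T)\lesssim\varepsilon^2$. In particular, $d_n$ reaches $1$ with probability $\lesssim\varepsilon^2$.

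Next suppose that $\tau_n>s$ and $|B_n(s)|_s\le\Lambda$, where $\Lambda\ge\sigma/\varepsilon$. Write $A_n=\alpha_1e_1+\alpha_2e_2$ and $B_n=\beta_1e_1+\beta_2e_2$, and put
\begin{equation*}
X=\frac{\psi(B_n)}{\psi(e_1)}=\beta_1+\beta_2g,\qquad Y=\frac{\chi(A_n)}{\chi(e_1)}=\alpha_1+\alpha_2h .
\end{equation*}
By \eqref{e.block} and \eqref{e.markov}, these are analytic functions of $Z_t$ between removals, as long as the site $n$ is alive. Stop at $\tau\wedge\tau_n$, or earlier if $|X-X_s|$ reaches $\Lambda/2$. Until then $|B_n|_t<2\Lambda$. By \eqref{e.size}, also $|A_n+B_n|_t\le2\sigma$, and hence $|\alpha_2|\lesssim\Lambda$. Therefore
\begin{equation*}
|X+\bar Y|\le|(\alpha_1+\beta_1)+(\alpha_2+\beta_2)g|+|\alpha_2||\bar h-g|\lesssim\sigma+\varepsilon\Lambda\lesssim\varepsilon\Lambda .
\end{equation*}
By \eqref{e.conformal}, $|X-X_s|$ reaches $\Lambda/2$ with probability $\lesssim\varepsilon^2$. Adding the probability that $\tau<T$, we see that $|B_n|_t$ reaches $2\Lambda$ before $\tau_n\wedge T$ with probability $\lesssim\varepsilon^2$.

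Fix $\varepsilon$ so that both probabilities are at most $2^{-130}$. The two estimates apply afresh at any later stopping time. Let $j=\lceil\log_2K\rceil$. The event in \eqref{e.osc1} requires $j$ successive displacements of $M_n$ by distance one. The event in \eqref{e.osc2} requires $j$ successive doublings of $\Lambda=\sigma/\varepsilon$. Each therefore has probability at most $2^{-130j}\le K^{-130}$.
\end{proof}

This fixes the constant $\varepsilon$ of Proposition~\ref{p.max}. The second ingredient is deterministic. Across a short site, the recursion depends only weakly on $z$.

\begin{lemma}\label{l.freeze}
Let $z$ and $z'=x'+iy'$ lie in $\C_+$, with $|z-z'|\le\varrho y'$ and $\varrho\ge1$. Suppose that $\ell_k=\ell_k(z')<1$, and write $d_k=d(M_k(z),M_k(z'))$. Then
\begin{gather}
\label{e.freeze1}
d_k\le d_{k+1}+2\varrho\ell_k,\\
\label{e.freeze2}
|(\Pi_k^z-\Pi_k^{z'})v|_{z'}\le6e^{d_k}\varrho\ell_k\,|v|_{z'},\qquad v\in V_{k+1}.
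\end{gather}
\end{lemma}

\begin{proof}
Put $\zeta=a_k^2M_{k+1}-b_k$ and $\eta=\im\zeta(z')$. The equation $J\psi=z\psi$ says that $M_k=-1/(z+\zeta)$. By \eqref{e.flux}, at the point $z'$ we have $\Phi_{k+1}=\eta|\psi_k|^2$ and $\Phi_k=(y'+\eta)|\psi_k|^2$. Hence
\begin{equation*}
y'/\eta=e^{\ell_k}-1\le2\ell_k .
\end{equation*}
Translation by $z$ does not increase $d$. Consequently
\begin{equation*}
d_k\le d\bigl(z+\zeta(z),z+\zeta(z')\bigr)+d\bigl(z+\zeta(z'),z'+\zeta(z')\bigr)\le d_{k+1}+|z-z'|/\eta ,
\end{equation*}
which is \eqref{e.freeze1}.

Given $v=\alpha\delta_k+\beta\delta_{k+1}$, define an element of $V_k$ by
\begin{equation*}
v'=\alpha\delta_k+\beta a_k^{-1}\bigl((x'-b_k)\delta_k-a_{k-1}\delta_{k-1}\bigr).
\end{equation*}
At the point $z$ we have $\psi(v-v')=\beta a_k^{-1}(z-x')\psi_k$. So, with norms taken in $V_k$,
\begin{equation*}
|\Pi_k^zv-v'|_z=|\beta|a_k^{-1}|z-x'|\,|\delta_k|_z .
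\end{equation*}
At $z'$ we have $|\delta_k|_{z'}^2\le1/(2\eta)$ in $V_k$, and $|v|_{z'}^2\ge\beta^2\eta/(2a_k^2)$ in $V_{k+1}$. Two uses of \eqref{e.distort} now give
\begin{equation*}
|\Pi_k^zv-v'|_{z'}\le e^{d_k}\frac{|z-x'|}{\eta}|v|_{z'}\le4e^{d_k}\varrho\ell_k|v|_{z'} .
\end{equation*}
With $z'$ in place of $z$, the same computation gives the bound $2\ell_k|v|_{z'}$. The two together prove \eqref{e.freeze2}.
\end{proof}

We turn to the Tree Lemma itself. Put
\begin{equation*}
z'=Z_s,\qquad K=\sigma^{-1/10},\qquad \varrho=\sigma^{-6},
\end{equation*}
and measure lengths at $z'$. By \eqref{e.norms}, $|B_k(s)|_s\le6\sigma\le\sigma/\varepsilon$ at every vertex of $G$.

Mark some vertices of $G$, starting with its right end. After marking $n$, mark the largest vertex $k<n$ of $G$ with $L[k,n)>\sigma^7$, if there is one. At most $16\sigma^{-7}+1$ vertices are marked. For each vertex $k$ of $G$ there is a marked vertex $n\ge k$ with $L[k,n)\le\sigma^7$.

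Discard the event that, after time $s$, the path leaves the disc $|z-z'|\le\varrho y'$ before it reaches $\R$. The harmonic measure of a semicircle shows that its conditional probability is $\lesssim1/\varrho$. Discard also the events in \eqref{e.osc1} and \eqref{e.osc2} for every marked vertex. The total conditional probability discarded is
\begin{equation*}
\lesssim\varrho^{-1}+\sigma^{-7}K^{-130}=2\sigma^6 ,
\end{equation*}
and so is at most $\sigma^5$ for small $\sigma$.

On the remaining event, fix a marked vertex $n$, and consider the vertices $k\le n$ of $G$ with $L[k,n)\le\sigma^7$. Summing \eqref{e.freeze1} gives $d_k(t)\le d_n(t)+2\sigma$. Hence
\begin{equation}\label{e.allk}
e^{d_k(t)/2}\le4K,\qquad s\le t<T.
\end{equation}
We measure the motion of $B_k$ in the fixed norm of time $s$. Set
\begin{equation*}
D_k\eqdef6\sigma+\sup_{s\le t<T}|B_k(t)-B_k(s)|_s .
\end{equation*}
The process $B_n$ is constant after $\tau_n$. So the bounds at the marked vertex, with \eqref{e.distort}, give $D_n\lesssim K^2\sigma$.

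Let $k<n$ and put $\gamma_k=96K^2\varrho\ell_k$. We claim that
\begin{equation}\label{e.step}
D_k\le(1+\gamma_k)D_{k+1}.
\end{equation}
If $\tau_k\le s$, then $B_k$ is constant from time $s$ on, and the claim is trivial. Otherwise let $t'=t\wedge\tau_k$. Since $\Pi_k\delta_k=\delta_k$, the recursion \eqref{e.rec} gives
\begin{equation*}
B_k(t)-B_k(s)=\Pi_k^{Z_{t'}}\bigl(B_{k+1}(t')-B_{k+1}(s)\bigr)+\bigl(\Pi_k^{Z_{t'}}-\Pi_k^{z'}\bigr)B_{k+1}(s).
\end{equation*}
For the norms $|\cdot|_s$, the map $\Pi_k^{z'}:V_{k+1}\to V_k$ is a contraction. By \eqref{e.freeze2} and \eqref{e.allk}, the map $\Pi_k^{Z_{t'}}$ differs from it by at most $\gamma_k$. This proves \eqref{e.step}.

The sum of the $\gamma_k$ is at most $96K^2\varrho\sigma^7=96\sigma^{4/5}\le1$. Therefore $D_k\le eD_n\lesssim K^2\sigma$. Finally, \eqref{e.norms}, \eqref{e.distort} and \eqref{e.allk} give
\begin{equation*}
\|B_k(t)\|_t\lesssim K|B_k(t)|_s\le KD_k\lesssim K^3\sigma=\sigma^{7/10}.
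\end{equation*}
For small $\sigma$ this is less than $\sigma^{1/2}$. The Tree Lemma is proved, and with it Theorem~\ref{t.main}.

\section{Proof of Theorem~\ref{t.div}}

We build the measure by splitting atoms into small clusters. The next lemma describes the effect of one splitting.

\begin{lemma}\label{l.split}
Let $t_1,\dots,t_d$ be distinct reals with positive masses $\mu_i$ of sum one. Let $\gamma_i>0$, and let $Q(t)=\prod(t-t_i)$. Let $\omega$ be a probability measure with finite support $Y\subset\R$ and orthonormal polynomials $p_r^\omega$. Place the mass $\mu_i\,\omega(y)$ at the point
\begin{equation*}
t_{i,y}=t_i+\delta\gamma_iy/Q'(t_i),\qquad 1\le i\le d,\ y\in Y.
\end{equation*}
For $0\le s<d$ and $0\le r<|Y|$, the orthonormal polynomials of this measure satisfy
\begin{equation*}
\lim_{\delta\downarrow0}p_{rd+s}(t_{i,y})=\gamma_i^r\,q_s^{(r)}(t_i)\,p_r^\omega(y),
\end{equation*}
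where the $q_s^{(r)}$ are the orthonormal polynomials for the masses $\mu_i\gamma_i^{2r}$ at the points $t_i$.
\end{lemma}

\begin{proof}
The polynomial $t^s(Q(t)/\delta)^r$ has degree $rd+s$ and a positive leading coefficient. Its value at $t_{i,y}$ tends to $t_i^s\gamma_i^ry^r$. These limits are linearly independent functions of $(i,y)$, so the Gram--Schmidt process commutes with the limit. The limits with second index less than $r$ span the functions $F(i)y^{r'}$, $r'<r$, with $F$ arbitrary. Projecting off this span replaces $y^r$ by a positive multiple of $p_r^\omega(y)$. It remains to orthonormalize the functions $t_i^s\gamma_i^r$, which gives the formula.
\end{proof}

\begin{lemma}\label{l.block}
For each $k\ge2$ there are a probability measure $\omega_k$ with $2^{k+1}$ atoms and a sequence $c=(c_r)_{0\le r<2^{k+1}}$, with $c_0=0$ and $\|c\|_2=1$, such that
\begin{equation*}
\omega_k\Bigl\{\max_n\Bigl|\sum_{r<n}c_rp_r^{\omega_k}\Bigr|>\frac{\sqrt k}7\Bigr\}>\frac1{44}.
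\end{equation*}
\end{lemma}

\begin{proof}
Choose $\theta\in(0,\pi/2)$ with $\tan\theta=k^{-1/2}$. Give the points $0$ and $1$ the masses $\cos^2\theta$ and $\sin^2\theta$. For this measure $\omega$, the matrix $U(y,r)=\sqrt{\omega(y)}\,p_r^\omega(y)$ is
\begin{equation*}
U=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
\end{equation*}
Start from one atom and apply Lemma~\ref{l.split} $k$ times, with this $\omega$ and with $\gamma_i=1$. We obtain a measure $\nu$ on points $t_\xi$, $\xi\in\{0,1\}^k$. Its orthonormal polynomials $q_n$ are such that $\sqrt{\nu(t_\xi)}\,q_n(t_\xi)$ is as close as we wish to
\begin{equation*}
U_k(\xi,n)\eqdef\prod_{l=1}^kU(\xi_l,n_l),\qquad n=\sum_{l=1}^kn_l2^{l-1}.
\end{equation*}

Apply the lemma once more. This time give the points $t_\xi$ the equal masses $2^{-k}$, take $\gamma_\xi^2=2^k\nu(t_\xi)$, and let $\omega$ be uniform on $\{-1,1\}$. The resulting measure $\omega_k$ is uniform on the pairs $(\xi,y)$. Its polynomial of degree $2^k+n$ is as close as we wish to $2^{k/2}yU_k(\xi,n)$. Put $c_r=2^{-k/2}$ for $r\ge2^k$, and $c_r=0$ otherwise.

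At the atom $(\xi,y)$, take the partial sum over $n<\bar\xi$, where $\bar\xi=\sum\xi_l2^{l-1}$. Sort these $n$ by the highest digit $l$ in which they differ from $\bar\xi$. Then $\xi_l=1$ and $n_l=0$. Each higher digit contributes a factor $\cos\theta$, and each lower digit contributes a row sum of $U$. Thus
\begin{equation*}
\sum_{n<\bar\xi}U_k(\xi,n)=\sin\theta\,\cos^{k-1}\theta\ H,\qquad H=\sum_{l=1}^k\xi_l\prod_{i<l}\bigl(1+(2\xi_i-1)\tan\theta\bigr).
\end{equation*}
For uniformly distributed $\xi$, each product is positive, has mean one, and has second moment at most $e$. So $\E H=k/2$ and $\E H^2\le ek^2$. By the Paley--Zygmund inequality, $H\ge k/4$ with probability at least $1/(16e)>1/44$. Since $\sin\theta\cos^{k-1}\theta\ge(ek)^{-1/2}$ and $4\sqrt e<7$, the lemma follows.
\end{proof}

Let $\omega^{(j)}$ and $c^{(j)}$ be given by Lemma~\ref{l.block} for $k=16^j$. Let $Y_j$ be the support of $\omega^{(j)}$, and let $E_j\subset Y_j$ be the set in that lemma. Start with $\mu_0=\delta_0$. Obtain $\mu_j$ from $\mu_{j-1}$ by Lemma~\ref{l.split}, with $\omega=\omega^{(j)}$, $\gamma_i=1$ and a small parameter $\delta_j$. The measure $\mu_j$ has $d_j=|Y_1|\cdots|Y_j|$ atoms $x_j(y_1,\dots,y_j)$. Define
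\begin{equation*}
c_{rd_{j-1}}=2^{-j}c_r^{(j)},\qquad j\ge1,\ 1\le r<|Y_j|,
\end{equation*}
and let all other coefficients be zero. Then $c\in\ell^2$.

As $\delta_j\to0$, the polynomials of $\mu_j$ of degree less than $d_{j-1}$ tend to those of $\mu_{j-1}$. The polynomial of degree $rd_{j-1}$ tends, on the atoms, to $p_r^{\omega^{(j)}}(y_j)$. We can therefore choose the $\delta_j$ in turn so that, for the polynomials of $\mu_j$ and every $i\le j$,
\begin{equation}\label{e.large}
\max_{n\le d_i}\Bigl|\sum_{d_{i-1}\le k<n}c_kp_k\bigl(x_j(y_1,\dots,y_j)\bigr)\Bigr|>\frac{2^i}7\qquad\text{whenever }y_i\in E_i .
\end{equation}
We also let the $\delta_j$ decrease so fast that the $x_j$ converge uniformly to an injective map $x$ on $\prod Y_j$.

Let $\mu$ be the image of $\prod\omega^{(j)}$ under $x$. It has compact, infinite support. Its moments, and hence its polynomials, are the limits of those of $\mu_j$. So \eqref{e.large} holds for $\mu$ at the points $x(y)$, with $\ge$ in place of $>$. The events $\{y_i\in E_i\}$ are independent and have probability greater than $1/44$. Almost surely infinitely many of them occur, and then $\mathcal Sc(x(y))=\infty$. By Corollary~\ref{c.main} and its proof, $\mu$ has neither an absolutely continuous part nor atoms.

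\section{Concluding Remarks}

The division of $\{w>0\}$ into pieces in Theorem~\ref{t.main} cannot be dropped. Spread each atom of $\omega_k$ over a short interval, with a common large density $w_0$. The first $2^{k+1}$ polynomials change very little. The inequality \eqref{e.weak}, with $E=\{w>0\}$ and $\lambda=\sqrt{w_0k}/7$, would then force $C\gtrsim k$.

\bigskip

Proposition~\ref{p.max} bounds sums of the Weyl solution $\psi$, and on $\Sigma$ the solutions $\psi$ and $\bar\psi$ are independent. The proof therefore gives a little more than we stated. For $c\in\ell^2$ and almost every $x\in\Sigma$, the series $\sum c_ku_k$ converges for every solution $u$ of $Ju=xu$. In particular it converges for the polynomials of the second kind.

\bigskip

We have treated only $L^2$, and only polynomials on the line. The argument rests on the factorization \eqref{e.factor}, the flux identity \eqref{e.flux} and the bound on the reflection coefficient. All three have counterparts for other one dimensional spectral problems, which suggests the following.

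\begin{conjecture}
Corollary~\ref{c.main} holds for orthogonal polynomials on the unit circle. It also holds for the eigenfunction expansions of half line Schr\"odinger operators, Dirac operators and canonical systems, almost everywhere on an essential support of the absolutely continuous spectrum.
\end{conjecture}

\end{document}
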